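\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\dist}{dist}

\title[Weakly self-interacting walks without symmetry]{Functional limit laws for weakly self-interacting random walks without symmetry in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
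We study nearest-neighbor walks on $\Z^d$, $d\ge4$, whose transition probabilities are close to those of simple random walk and depend in an arbitrary way on the past trajectory near the current site. Under a polynomial bound on exit times from balls, we prove that the walk is transient, has a deterministic velocity, and after centering and diffusive scaling converges to a nondegenerate Brownian motion. No symmetry, martingale property or ballisticity is assumed, and the velocity may vanish. In particular, the result covers all excited random walks with weak periodic or Markovian cookie stacks.
\end{abstract}

\maketitle

\section{Introduction}

An excited random walk (ERW) on $\Z^d$ takes its instructions from stacks of \emph{cookies} stored at the sites. A cookie is a probability vector on the $2d$ unit steps, and on its $j$-th visit to $x$ the walk steps according to the $j$-th cookie at $x$. We will be interested in the following stacks. Fix cookies $\omega^1,\dots,\omega^N$ and a stochastic matrix $\mathsf K$ on $\{1,\dots,N\}$ with a unique stationary distribution. The stacks are \emph{Markovian} if the labels of the cookies at the different sites form i.i.d.\ Markov chains with matrix $\mathsf K$. A cyclic $\mathsf K$ with a deterministic initial state gives \emph{periodic} stacks.

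On $\Z$ these walks are well understood. Recurrence criteria and limit laws in the transient case were found in \cite{KOS,KP17}. Kosygina and Peterson \cite{KP16} showed that with periodic stacks, in the non-boundary recurrent case, the scaling limit is a Brownian motion perturbed at its extrema. Their conjecture that the same holds for Markovian stacks was proved in \cite{KMP}, and a general one-dimensional theory has since been developed in \cite{KMMP}. All of this rests on Ray--Knight descriptions of the local times, which are not available when $d\ge2$.

In higher dimensions, the limit theorems that we know of for ERWs and similar walks use one of the following additional structures (see also the survey \cite{KZ}).
\begin{itemize}
\item \textbf{A preferred direction.} All drifts point into one half-space, which makes the walk ballistic \cite{BW,BR,MPRV}.
\item \textbf{A priori control of self-intersections.} The walk has many simple random walk coordinates or a fixed drift, so that cut times \cite{BSZ} or the lace expansion \cite{HH} can be used.
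\item \textbf{The martingale property.} All cookies are centered, as in \cite{CGLL}.
\item \textbf{Lattice symmetry.} This is the setting of Bricmont and Kupiainen \cite{BK} for weak random environments, and of Elboim and Kozma \cite{EK}, who proved that once-reinforced random walk with small reinforcement is diffusive for $d\ge6$.
\end{itemize}
A periodic stack generally has none of these. Its cookies push in different directions, and the velocity is decided by the distribution of the local times, which is itself unknown. The purpose of this paper is to show that for weak interactions in $d\ge4$ no such structure is needed.

It is natural to work with a general \emph{rule} $p$. It assigns to each finite nearest-neighbor path $\gamma=(\gamma_0,\dots,\gamma_n)$ a probability vector $p(\cdot\,|\,\gamma)$ on the unit steps. The associated walk has $X_0=0$ and
\[
P(X_{n+1}-X_n=\xi\mid X_0,\dots,X_n)=p(\xi\mid X_0,\dots,X_n).
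\]
In the same way the rule defines a random \emph{continuation} of any finite path.

\begin{asm}[Range $L$]\label{a1}
The vector $p(\cdot\,|\,\gamma)$ is determined by the chronological list of those pairs $(\gamma_i-\gamma_n,\gamma_{i+1}-\gamma_n)$, $i<n$, for which $|\gamma_i-\gamma_n|\le L$.
\end{asm}

\begin{asm}[Strength $\e$]\label{a2}
$|p(\xi\,|\,\gamma)-\frac1{2d}|\le\e$ for all $\gamma$ and $\xi$.
\end{asm}

\begin{asm}[No traps]\label{a3}
For every $\gamma$ and $r\ge2$, with probability at least $1/2$ the continuation of $\gamma$ moves farther than $r$ from the endpoint of $\gamma$ within $r^q$ steps.
\end{asm}

\subsection{Main results: functional limit theorems for weak interactions}

\begin{thm}\label{main}
Let $d\ge4$, $L\ge0$ and $q\ge1$. There is $\e_0=\e_0(d,L,q)>0$ with the following property. If Assumptions \ref{a1}--\ref{a3} hold with $\e\le\e_0$, then there are $v\in\R^d$ and a positive definite matrix $\Sigma$ such that almost surely $|X_n|\to\infty$ and $X_n/n\to v$, and
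\[
\left\{\frac{X_{\fl{nt}}-ntv}{\sqrt n}\right\}_{t\ge0}\ \Longrightarrow\ \{\Sigma^{1/2}B_t\}_{t\ge0}
\]
in the Skorokhod $J_1$ topology, where $B$ is a standard Brownian motion. Among such rules, $v$ and $\Sigma$ are continuous with respect to pointwise convergence of $p$.
\end{thm}

\begin{cor}\label{cookie}
Let $d\ge4$. For every $\mathsf K$ there is $\e>0$ such that the conclusions of Theorem \ref{main} hold, under the averaged law, for every ERW with Markovian stacks whose cookies satisfy $|\omega^i(\xi)-\frac1{2d}|\le\e$. In particular they hold for all sufficiently weak periodic stacks of a given period.
\end{cor}

\begin{rem}
The case $v=0$ does occur for stacks that are neither centered nor symmetric; see Section \ref{sec:cookie}. The theorem also applies to weak i.i.d.\ stacks with boundedly many cookies of arbitrary directions, and to weakly once-reinforced random walk, so it contains the main theorem of \cite{EK}.
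\end{rem}

\subsection{Overview of ideas and structure of the paper}
We show by induction on scales that the walk is close to a concatenation of independent shorter copies of itself. This scheme and its combination with strong approximation come from Elboim and Sly \cite{ES} and Elboim and Kozma \cite{EK}. We take two more ideas from \cite{EK}. One is to let an adversary control the walk outside a region, which makes distant regions behave as if they were independent. The other is to use capacity to exclude dense pieces of trajectory.

Without symmetry, a drift of unknown size may become visible at any scale, or at none. We treat all these cases together by working in infinite tubes parallel to the current estimate of the velocity. Across the tubes the walk looks like a driftless Brownian motion in $d-1\ge3$ dimensions. This is enough to show, by a Green function argument, that the adversary cannot spoil the interior of a tube. In $d=4$ the past is only marginally avoidable, and volume bounds are too crude. We describe it instead by a measure that retains the logarithmic gain in its capacity, and we pass its few dense scales by tilting the drift along the tube.

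Section \ref{sec:concat} derives a Brownian approximation from the concatenation property. Section \ref{sec:prelim} sets up two inductive statements, which are proved in Sections \ref{sec:couple} and \ref{sec:geom}. The proof of Theorem \ref{main} is completed in Section \ref{sec:end}, and Section \ref{sec:cookie} treats cookie stacks.

\section{Concatenations of fresh walks}\label{sec:concat}

We write $W$ for the \emph{fresh walk}, that is, the walk started at $0$ with no past. Put $\nu=2000$ and consider the following statement.

\medskip\noindent$\bA(t)$: \emph{For every integer $s\in[t^{0.8},t^{0.9}]$, the walk $W$ can be coupled with a concatenation $Y$ of independent copies of $W[0,s]$ so that $P(\max_{n\le t}|W_n-Y_n|>t^{0.3})\le t^{-\nu}$.}

\medskip
We will use the following theorem of G\"otze and Zaitsev \cite{GZ}. Let $\xi_1,\dots,\xi_N$ be i.i.d.\ centered vectors in $\R^d$ whose covariance matrix has condition number at most $2$. Then they can be coupled with i.i.d.\ centered Gaussian vectors $\zeta_i$ of the same covariance so that
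\begin{equation}\label{GZ}
E\max_{j\le N}\Big|\sum_{i\le j}(\xi_i-\zeta_i)\Big|^\nu\le C(d,\nu)\,N\,E|\xi_1|^\nu.
\end{equation}

\begin{lem}\label{BM}
There are $t_0$ and $\e_1\in(0,\frac1{4d})$, depending only on $d$, with the following property. Let $\e\le\e_1$ and $t_0\le T\le\infty$, and suppose that $\bA(t)$ holds for all integers $t\le T$. Then there are $v$ and $\Sigma$, with the eigenvalues of $d\Sigma$ in $[0.9,1.1]$, such that for each integer $t\in[t_0,T]$ the walk $W$ can be coupled with a Brownian motion $\beta$ of drift $v$ and covariance $\Sigma$ so that
\[
P\Big(\max_{n\le t}|W_n-\beta_n|>\frac{t^{0.48}}{2\sqrt d}\Big)\le t^{-20}.
\]
\end{lem}

\begin{proof}
Let $s_k=2^{\fl{1.12^k}}$. For large $k$ we have $s_{k+1}^{0.8}\le s_k\le s_{k+1}^{0.9}$, and $s_k$ divides $s_{k+1}$. Define
\[
v_k=\frac{EW_{s_k}}{s_k},\qquad\Sigma_k=\frac{\operatorname{Cov}(W_{s_k})}{s_k},\qquad M_k=s_k^{-1/2}\Big\|\max_{n\le s_k}|W_n-nv_k|\Big\|_\nu.
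\]
In the coupling given by $\bA(s_{k+1})$ with $s=s_k$, the maximal error has $L^\nu$ norm at most $2s_{k+1}^{0.3}$. Hence for every unit vector $u$,
\begin{equation}\label{cauchy}
|v_{k+1}-v_k|\le2s_{k+1}^{-0.7},\qquad\big|(u\cdot\Sigma_{k+1}u)^{1/2}-(u\cdot\Sigma_ku)^{1/2}\big|\le2s_{k+1}^{-0.2}.
\end{equation}
The inequalities of Doob and Rosenthal give
\[
M_{k+1}\le C\big(1+(\operatorname{tr}\Sigma_k)^{1/2}+(s_{k+1}/s_k)^{1/\nu-1/2}M_k\big).
\]
Fix a large $k_0$, and then $\e_1$ so small that $d\Sigma_{k_0}$ is very close to the identity. For $k\ge k_0$ with $s_k\le T$ it follows that the eigenvalues of $d\Sigma_k$ lie in $[0.9,1.1]$ and that $M_k\le C$. Let $(v,\Sigma)$ be the last of the pairs $(v_k,\Sigma_k)$ with $s_k\le T$, or their limit if $T=\infty$.

Given a large $t\le T$, choose $k$ with $s_k\in[t^{0.8},t^{0.9}]$. Apply $\bA(t)$ with $s=s_k$, and apply \eqref{GZ} to the centered increments of the pieces. There are at most $t^{0.2}+1$ pieces, and their fluctuations have $L^\nu$ norm at most $Ct^{0.45}$. By Markov's inequality, outside an event of probability $Ct^{-39}$ the walk is within $Ct^{0.47}$ of a Brownian motion with parameters $(v_k,\Sigma_k)$. By \eqref{cauchy}, $t|v_k-v|\le Ct^{0.38}$ and $\|\Sigma_k^{1/2}-\Sigma^{1/2}\|\le Ct^{-0.17}$. So the parameters can be replaced by $(v,\Sigma)$ at a smaller cost.
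\end{proof}

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:geom} we fix a finite $T\ge t_0$, assume $\bA(t)$ for $t\le T$, and take $(v,\Sigma)$ from Lemma \ref{BM}. We change coordinates by $\Sigma^{-1/2}$ followed by a rotation, so that $\beta$ has identity covariance and drift $be_d$ with $b\ge0$. The error in Lemma \ref{BM} is then at most $t^{0.48}$. Steps have length between $1$ and $2\sqrt d$, and past points at distance more than $L'=2\sqrt d\,L$ have no influence on the next step. All estimates below are uniform in $T$ and in this change of coordinates.

We use the exponents
\[
\kappa=\frac{10^{-4}}d,\qquad\lambda=\frac\kappa{100},\qquad\delta=\frac1{1000q},\qquad K=\frac{10(d+1+10\nu)}\delta.
\]
A constant $J=J(d,L,q)$ will be fixed in Section \ref{sec:geom}. After that we choose $R_0\ge t_0$ so large that all the asymptotic estimates below hold at scales above $R_0^{1/2}$, and we put $t_1=R_0^{100/\delta}$. Finally we choose $\e_0\le\e_1$ so small that
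\begin{equation}\label{base}
\begin{gathered}
\text{every continuation can be coupled to agree with simple random walk}\\
\text{for $t_1$ steps, with probability at least $1-t_1^{-10\nu}$.}
\end{gathered}
\end{equation}

\subsection{Tubes, thin sets and doors}
For $x\in\R^d$ let $\bar x\in\R^{d-1}$ consist of its first $d-1$ coordinates, and call $x\cdot e_1$ its \emph{height}. We write $B(y,r)$ for balls in $\R^{d-1}$ and
\[
\T(y,r)=\{x:|\bar x-y|\le r\},\qquad D_\ell=\{x:|\bar x|\le\ell,\ |x_d|\le\ell+b\ell^2\}.
\]
For a given path, $N_n(y,r)$ is the number of its \emph{visits} to the tube $\T(y,r)$ begun by time $n$. A visit begins on entering $\T(y,r)$, or at time $0$ if the path starts there, and ends on leaving $\T(y,2r)$. We set $m(r)=\log^2r$.

For an integer $S$ put $\rho=S^{1-20\lambda}$ and $w=S^{1-19\lambda}$. A finite set $A\subset\R^d$ is \emph{$(y,S,J)$-thin} if there are at most $J$ tubes of radius $S^{1-18\lambda}$ and a finite measure $\mu$ on $\R^d$ such that
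\begin{align}
\int\frac{\mu(dx)}{(\rho+|\bar x-y'|)^2}&\le J\log S&&\text{for all }y'\in\R^{d-1},\label{T1}\\
\sum_{\ell}\frac{\mu(a+D_\ell)}{\ell^2}&\ge\frac{\log S}J&&\text{for all }a\in A\cap\T(y,S)\text{ outside these tubes}.\label{T2}
\end{align}
Here $\ell$ runs over the powers of $2$ in $[\rho,w]$. Thinness passes to subsets, and the union of two $(y,S,J)$-thin sets is $(y,S,2J)$-thin.

A time $n$ is an \emph{$h$-door} of a path $\gamma$ if no earlier point of $\gamma$ in $\T(\bar\gamma_n,h)$ is higher than $\gamma_n$ by more than $1$. For $t>t_1$, we call $\gamma$ \emph{$t$-clear} on a time interval $I$ if
\begin{itemize}
\item every subinterval of $I$ of length at least $t^{0.01}$ contains a $t^{\delta/2}$-door, and
\item $\gamma[0,n]$ is $(\bar\gamma_n,S,J)$-thin for all $n\in I$ and all integers $S\in[t^{\delta/4},t^{1/2}]$.
\end{itemize}
For $t\le t_1$ every path is declared $t$-clear.

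\subsection{The inductive statements}
Let $z\in\Z^{d-1}$ and let $R$ be an integer. A path $\gamma[0,n]$ is \emph{regular at $(z,R)$} if the following hold.
\begin{enumerate}
\item[(R1)] For all $y\in B(z,10R)$ and all integers $S\in[R^{1-\kappa/2},R^{1-\kappa/8}]$, we have $N_n(y,S)\le m(S)$ and $\gamma[0,n]$ is $(y,S,J)$-thin.
\item[(R2)] Every subinterval of $[0,n]$ of length at least $R^{9q}$, at whose start the path is in $\T(z,10R)$, contains an $R^{1/2}$-door.
\item[(R3)] Every passage from $\T(z,R)$ to the complement of $\T(z,2R)$ takes more than $R^2/\log^3R$ steps.
\end{enumerate}
A \emph{defect at $(z,R)$} occurs at time $n$ if $N_n(z,R)\le m(R)$ but $\gamma[0,n]$ is not regular at $(z,R)$.

A random nearest-neighbor path with any starting point is \emph{admissible} in a tube if, whenever it is in the tube, its next step has conditional law $p$ given its past. Outside the tube it may behave arbitrarily. We will prove the following two statements.

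\medskip\noindent$\bG(R)$: \emph{For every $z$ and every process admissible in $\T(z,50R)$, the probability that a defect ever occurs at $(z,R)$ is at most $R^{-K}$.}

\medskip\noindent$\bC(t)$: \emph{The continuation $X$ of any path of length $n_0$ can be coupled with $W$ so that, with probability at least $1-t^{-2\nu}$, we have $|X_{n_0+n}-X_{n_0}-W_n|\le t^{0.03}$ for every $n\le t$ such that $X$ is $t$-clear on $[n_0,n_0+n]$.}

\medskip
By \eqref{base}, $\bC(t)$ holds for $t\le t_1$. If $t_0\le t\le T$, then $\bC(t)$ and Lemma \ref{BM} couple the continuation of any path with $\beta$ so that, with probability at least $1-t^{-10}$,
\begin{equation}\label{block}
|X_{n_0+n}-X_{n_0}-\beta_n|\le2t^{0.48}\quad\text{for all $n\le t$ such that $X$ is $t$-clear on }[n_0,n_0+n].
\end{equation}

Suppose $R^{\delta/10}\ge R_0$. We say that $(y,R)$ has \emph{failed} once a defect has occurred at some $(y',S)$ with $|y'-y|\le10R$ and $R^{\delta/10}\le S\le R$. If $\bG(S)$ holds for $R_0\le S\le R$, then a union bound gives
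\begin{equation}\label{fail}
P\big((y,R)\text{ ever fails}\big)\le R^{-10\nu}\quad\text{for every process admissible in }\T(y,60R).
\end{equation}

\begin{lem}\label{descent}
Let $R\le t\le R^{1.99}$. Suppose that $N_n(y,R)\le m(R)$ and that $(y,R)$ has not failed by time $n$. Then the path is $t$-clear on every subinterval of $[0,n]$ that it spends in $\T(y,9R)$.
\end{lem}

\begin{proof}
We may assume $t>t_1$, so that $R^{\delta/10}\ge R_0$. We claim that $\gamma[0,n]$ is regular at $(y',S)$ for all $y'\in\Z^{d-1}\cap B(y,10R)$ and all integers $S\in[R^{\delta/10},R^{1-\kappa/8}]$. Since there are no defects, it is enough to check that $N_n(y',S)\le m(S)$. For $S\ge R^{1-\kappa/2}$ this is (R1) at $(y,R)$. For smaller $S$ it is (R1) at $(y',\fl{S^{1/(1-\kappa/4)}})$, by downward induction on $S$. The thinness required for clearness now follows from (R1), and the doors from (R2) at scale $\ce{t^\delta}$.
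\end{proof}

\subsection{Avoiding a thin set}

\begin{lem}\label{avoid}
Fix $J'$ and $\theta>0$, and let $S$ be large. Let $A$ be $(y,S,J')$-thin, and let $\beta$ start at a point $x\in\T(y,S/2)$ with $\dist(\bar x,\bar A)\ge S^{1-16\lambda}$. Put $T_S=\fl{S^{2-\lambda}}$. With probability at least $S^{-\theta}$, up to time $T_S$ the path $\beta$ stays in $\T(\bar x,S^{1-\lambda/4})$ and at distance more than $\rho$ from $A$, and $\dist(\bar\beta_{T_S},\bar A)\ge S^{1-15\lambda}$.
\end{lem}

\begin{proof}
Constants in this proof may depend on $J'$. Let $A'$ be the part of $A\cap\T(y,S)$ outside the exceptional tubes, let $F$ be its closed $\rho$-neighborhood, and put $\tau_0=S^{2-33\lambda}$. By \eqref{T2},
\begin{equation}\label{mass}
\mu(a+D_w)\ge c\rho^2\log S\qquad\text{for }a\in A'.
\end{equation}
Since $\mu(\T(y,2S))\le CS^2\log S$ by \eqref{T1}, the set $\bar A'$ is covered by $CS^{40\lambda}$ balls of radius $3w$.

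The following three events depend only on $\bar\beta$, and each has probability $o(1)$.
\begin{itemize}
\item $\bar\beta$ moves by $S^{1-16\lambda}/2$ before time $\tau_0$, or by $S^{1-\lambda/4}$ before time $T_S$.
\item $\beta$ comes within $\rho$ of an exceptional tube that meets $A$. This has probability at most $CS^{-2\lambda}$, because $d-1\ge3$.
\item $\bar\beta_{T_S}$ is within $S^{1-15\lambda}$ of the projection of $A\cap\T(y,S)$. By the covering above, this has probability at most $CS^{40\lambda}(S^{-14.5\lambda})^3$.
\end{itemize}
Let $Q$ be the law of $\beta$ with an additional deterministic drift $g(t)e_d$. It gives the same law to $\bar\beta$, and $P(\cdot)\ge Q(\cdot)^2\exp(-\int g^2)$ by Cauchy--Schwarz. So it suffices to find $g\ge0$ with $\int g^2\le\frac\theta2\log S$ such that the $Q$-probability of avoiding $F$ during $[\tau_0,S^{2-\lambda}]$ is bounded below uniformly in $S$.

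\emph{Choice of $g$.} We use constants $\eta,M,I$, chosen in this order. Let $\tau_i=\tau_0S^{32\lambda i/I}$ for $0\le i\le I$, and let $\mathcal K_i$ be the set of $k$ for which $[4^k,4^{k+1}]$ meets $[\tau_i,2\tau_{i+1}]$. Put
\[
\Pi_i=\sum_{k\in\mathcal K_i}\frac1{4^k\log S}\int\exp\Big(-\frac{|\bar u-\bar x|^2}{20\cdot4^k}\Big)\mu(du).
\]
By \eqref{T1}, $\sum_i\Pi_i\le C$ with $C$ independent of $I$. Call $i$ \emph{heavy} if $\Pi_i>\eta$. Let $g(t)=M/\sqrt t$ on $[\tau_i,2\tau_{i+1}]$ for all heavy $i$, and $g=0$ elsewhere. There are at most $C/\eta$ heavy indices, so $\int g^2\le\frac\theta2\log S$ if $I$ is large.

\emph{One time range.} Condition on the path up to time $\tau_{i-1}$, where $\tau_{-1}=0$, and suppose that $\bar\beta$ is then within $\sqrt{\tau_i}$ of $\bar x$. We claim that $F$ is hit during $[\tau_i,\tau_{i+1}]$ with conditional $Q$-probability at most $1/8$.

Let $M_i=M$ for heavy $i$ and $M_i=0$ otherwise. Integrate the Gaussian density of $\beta_t$ over $t\in[4^k,4^{k+1}]$, using that the mean of the last coordinate increases at speed at least $b+M_i2^{-k-1}$. This shows that the expected occupation density of $\beta[\tau_i,2\tau_{i+1}]$ at $u$ is at most
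\begin{equation}\label{green}
C\sum_{k\in\mathcal K_i}\frac{2^{k(2-d)}}{1+M_i+b2^k}\exp\Big(-\frac{|\bar u-\bar x|^2}{20\cdot4^k}\Big).
\end{equation}
The bound does not depend on $u_d$, and it remains valid at all points whose projection is within $4w$ of $\bar u$. For any function $V\ge0$, the probability of hitting $F$ is at most $E\int_{\tau_i}^{2\tau_{i+1}}V(\beta_t)\,dt$ divided by the infimum, over starting points in $F$ and starting times after $\tau_0$, of the expected integral of $V(\beta)$ over the next $w^2$ units of time. Note that $g\le1/w$.

If $b\le1/w$, let $V(u)$ be $\rho^{-d}$ times the $\mu$-mass of the Euclidean ball of radius $\rho$ about $u$. The numerator is at most $Cw^{4-d}\Pi_i\log S/(1+M_i)$, by \eqref{green} and $d\ge4$. During time $w^2$, the occupation density at distance $s\le6w$ from the starting point is at least $cs^{2-d}\ge cw^{4-d}s^{-2}$. So \eqref{T2} bounds the denominator below by $cw^{4-d}\log S$. The ratio is at most $C\Pi_i/(1+M_i)$, which is at most $1/8$ for small $\eta$ and large $M$.

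If $b>1/w$, let $V(u)=\mu(u+D_{4w})/|D_w|$, where $|D_w|\asymp bw^{d+1}$. The numerator is at most $Cb^{-1}\tau_0^{(3-d)/2}\log S$. With probability at least $c$ the displacement of $\beta$ stays in $D_{2w}$ for time $w^2$. So by \eqref{mass} the denominator is at least $cb^{-1}w^{1-d}\rho^2\log S$. The ratio is at most $C(w/\rho)^2(w/\sqrt{\tau_0})^{d-3}\le CS^{-\lambda/2}$. This proves the claim.

\emph{All time ranges.} Let $a_i$ be the $Q$-probability of avoiding $F$ during $[\tau_0,\tau_i]$, with $a_0=1$. The claim gives $a_1\ge7/8$ and $a_{i+1}\ge a_i-a_{i-1}/8-o(1)$. By induction $a_{i+1}\ge a_i/2$, so $a_I\ge2^{-I}$.
\end{proof}

\section{Coupling with a fresh walk}\label{sec:couple}

The goal of this section is to deduce $\bC(t)$ from the statements at smaller scales.

\subsection{Estimates for the fresh walk}

\begin{lem}\label{clear}
Let $R\ge R_0$, and suppose $\bG(S)$ holds for $R_0\le S\le R$. With probability at least $1-R^{-10\nu}$, up to time $R^2/\log^3R$ the walk $W$ stays in $\T(0,2R)$ and is $t$-clear for every $t\in[R,R^{1.99}]$.
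\end{lem}

\begin{proof}
Up to and including the exit time from $\T(0,2R)$ we have $N_n(0,R)=1$. Apply (R3), \eqref{fail} and Lemma \ref{descent}. If $R^{\delta/10}<R_0$, then clearness is automatic and only $\bG(R)$ is needed.
\end{proof}

Call an integer $h$ \emph{accessible} if $h^{1.96}\le T$, if $\bC(t)$ holds for $t\le h^{1.96}$, and if $\bG(S)$ holds for $R_0\le S\le\ce{h\log^2h}$.

\begin{lem}\label{track}
Let $h\ge R_0$ be accessible and let $n_0\le h^2$. There is a coupling in which $\beta$ is independent of $W[0,n_0]$ and, with probability at least $1-h^{-15}$,
\[
|W_{n_0+n}-W_{n_0}-\beta_n|\le h^{0.99}\quad\text{and}\quad|\bar W_n|\le3h\log^2h\qquad\text{for all }n\le h^2.
\]
\end{lem}

\begin{proof}
Apply \eqref{block} on consecutive intervals of length $t=\fl{h^{1.96}}$, starting at time $n_0$, and use Lemma \ref{clear} with $R=\ce{h\log^2h}$. The total error is at most $Ch^{0.04}t^{0.48}\le h^{0.99}$.
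\end{proof}

Fix a step $\xi_*$ of height at least $1/2$, and let $\ell_0=\ce{2L'+4}$. Let $H(h)$ be the event that
\begin{itemize}
\item the first $\ell_0$ steps of $W$ equal $\xi_*$;
\item $W_n$ has height more than $L'+1$ for $\ell_0\le n\le h^2$, and height at least $h$ for $n=h^2$;
\item $W[0,h^2]\subset\T(0,3h\log^2h)$.
\end{itemize}

\begin{lem}\label{half}
If $h\ge R_0^{1/2}$ is accessible, then $P(H(h))\ge h^{-2}$.
\end{lem}

\begin{proof}
For simple random walk the probability is at least $c/h$, so \eqref{base} settles the case $h^2\le t_1$. Otherwise let $h'=\ce{h^{0.995}}$ and apply Lemma \ref{track} with $n_0=h'^2$. With probability at least $ch'/h$, the height of $\beta$ stays above $-h'/2$ for time $h^2-h'^2$ and ends above $2h$. By induction, $P(H(h))\ge c(h'/h)h'^{-2}-h^{-15}\ge h^{-2}$.
\end{proof}

\begin{lem}\label{escape}
Let $t>t_1$, and let $\ce{t^{1/2}}$ be accessible. Suppose that $A$ is $(0,S,2J)$-thin for all integers $S\in[t^{\delta/4},t^{1/2}]$, and that no point of $A\cap\T(0,t^{\delta/2})$ has height more than $1$. With probability at least $t^{-0.002}$, the first $\ell_0$ steps of $W$ equal $\xi_*$ and $\dist(W_n,A)>L'$ for $\ell_0\le n\le\ce{t^{0.99}}$.
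\end{lem}

\begin{proof}
Let $h=\fl{t^{\delta/4}}$, $S_1=\ce{h^{1+\lambda}}$ and $S_{i+1}=\fl{S_i^{1+\lambda/2}}$, stopping at the first index with $T_{S_i}\ge t^{0.99}$. The number of indices is bounded, and all the $S_i$ lie in $[t^{\delta/4},t^{1/2}]$.

On $H(h)$ the walk avoids $A$ as required up to time $h^2$, and then satisfies the hypotheses of Lemma \ref{avoid} with $y=0$ and $S=S_1$. Now run it for the successive durations $T_{S_1},T_{S_2},\dots$. At stage $i$ use Lemma \ref{track} at scale $S_i$, and Lemma \ref{avoid} with $\theta=10^{-4}\lambda$. We have $S_i^{0.99}+L'<S_i^{1-20\lambda}$ and $S_i^{1-15\lambda}-S_i^{0.99}\ge S_{i+1}^{1-16\lambda}$. So a successful stage keeps $W$ at distance more than $L'$ from $A$, and leaves it in position for the next stage. The probability $a_i$ of success through stage $i$ therefore satisfies
\[
a_0\ge h^{-2},\qquad a_i\ge S_i^{-\theta}a_{i-1}-S_i^{-15}.
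\]
Since $\sum_{j\le i}\log S_j\le(3/\lambda)\log S_i$, induction gives $a_i\ge2^{-i}h^{-2}S_i^{-0.0003}$, and the lemma follows.
\end{proof}

\subsection{The coupling}

\begin{prop}\label{propC}
Let $t_1<t\le T$. If $\bC(t')$ holds for $t'<t$, and $\bG(R)$ holds for all $R\ge R_0$ with $R^{1.96}<t$, then $\bC(t)$ holds.
\end{prop}

\begin{proof}
We build $X$ and $W$ by repeating two operations.

\emph{Waiting.} Advance $X$ alone until it is at a $t^{\delta/2}$-door, and then do the same with $W$.

\emph{Trial.} Advance both walks together, with maximally coupled steps, up to and including the first pair of steps that differ.

When $X$ has made $t$ new steps or $W$ has made $2t$ steps, we stop and complete the two paths independently. Every step is drawn from the correct conditional law, so this is a coupling.

Call a trial \emph{proper} if, when it begins, both walks have been $t$-clear since the construction started. Let $A$ be the union of the two pasts, each translated so that the current position is $0$. For a proper trial, $A$ satisfies the hypotheses of Lemma \ref{escape}. Consider a path in the event of that lemma. Both walks take each of its first $\ell_0$ steps with probability at least $1/(4d)$. At each later step, by Assumption \ref{a1}, both have the transition probabilities of the fresh walk. Hence a proper trial lasts $t^{0.99}$ steps, or until we stop, with conditional probability at least $ct^{-0.002}$.

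This can happen at most $t^{0.01}+1$ times. So outside an event of probability $\exp(-t^c)$ there are at most $t^{0.015}$ proper trials. By Lemma \ref{clear} with $R=\ce{t^{0.505}}$, the walk $W$ is $t$-clear on $[0,2t]$ with probability at least $1-t^{-5\nu}$. On these two events, and for as long as $X$ is clear, all trials are proper and each wait takes at most $t^{0.01}+1$ steps. Thus the two sequences of steps agree after at most $t^{0.026}$ steps are deleted from each. This gives an error of at most $Ct^{0.026}\le t^{0.03}$.
\end{proof}

\section{Regularity at the next scale}\label{sec:geom}

\begin{prop}\label{propG}
Let $R\ge R_0$ and $R^{1.96}\le T$. If $\bG(S)$ holds for $R_0\le S<R$, and $\bC(t)$ holds for $t<R^{1.96}$, then $\bG(R)$ holds.
\end{prop}

The proof occupies this section. Fix $z$ and a process $X$ admissible in $\T(z,50R)$, and put
\[
r=\fl{R^{1-\kappa}},\qquad\Delta=\fl{r^{1.96}},\qquad f=r\log^3R,\qquad t_*=R^2\log^2R.
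\]
An event is \emph{likely} if its probability is at least $1-R^{-2K}$. We will introduce a bounded number of likely events, work on their intersection, and show that there is no defect at $(z,R)$ there. The constants $c,C$ depend only on $d,L,q$. In particular they do not depend on $J$, or on the constant $N_0$ of Step 3.

We use two standard consequences of the exponential supermartingale inequality. Let $U_i\ge0$ be adapted, and let $E_i$ denote conditional expectation given the past before $U_i$. It is likely that, for all partial sums,
\begin{align}
\textstyle\sum U_i&\le C\big(\textstyle\sum a_i+\log R\big)&&\text{if }E_ie^{cU_i}\le e^{Ca_i}\text{ with $a_i$ predictable},\label{upper}\\
\textstyle\sum E_iU_i&\le C\big(\textstyle\sum U_i+\log R\big)&&\text{if }E_iU_i^2\le CE_iU_i.\label{lower}
\end{align}
By increasing $C$, we may apply these to polynomially many sequences at once.

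\medskip
\textbf{Step 1: Few tiles fail.}
The \emph{tiles} are the points of $\fl{r/d}\Z^{d-1}\cap B(z,40R)$. There are at most $r^{0.005}$ of them, and every point of $B(z,39R)$ is within $r$ of a tile. A tile $y$ \emph{fails} when $(y,r)$ fails. If $\Delta\le t_1$, we declare that no tile ever fails.

Take tiles $y_1,\dots,y_k$ for which the tubes $\T(y_i,60r)$ are disjoint. Let $\phi_i(\gamma)$ be the supremum of the probability that $y_i$ fails, over all extensions of $\gamma$ that are admissible in $\T(y_i,60r)$. If $\gamma$ ends in this tube, then $\phi_i$ does not increase on average under a step drawn from $p$. If $\gamma$ ends outside it, then $\phi_i$ does not increase under any step. Hence $\prod_i\phi_i(X[0,n])$ is a supermartingale, and by \eqref{fail} all $k$ tiles fail with probability at most $r^{-k}$. Taking $k=\ce{3K}$ and summing over the choices of tiles, we see that it is likely that at most $C$ tiles ever fail.

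\medskip
\textbf{Step 2: Excursions.}
A tile $y$ that has not failed becomes \emph{saturated} when $N_n(y,r)$ exceeds $m(r)/2$. A tile is \emph{spoiled} if it has failed or is saturated. We construct $X$ by alternating \emph{idle} phases, in which its steps are simply drawn from their conditional law, with \emph{excursions}.

An excursion begins as soon as no excursion is running and $X\in\T(y,r)$ for some unspoiled tile $y$. Let $O_i$ be the union of the open balls of radius $8r$ about the tiles that are unspoiled when excursion $i$ begins.

An excursion consists of \emph{blocks}. For each block we use \eqref{block} with $t=\Delta$ to sample a continuation of the current path together with a Brownian segment of duration $\Delta$. The process $X$ copies this continuation for $\Delta$ steps, except that the block is cut short if $\bar X$ moves by more than $r^{0.99}$. The unused part of the continuation is discarded. A block is \emph{faulty} if it is cut short, or if $X$ deviates from the segment by more than $2\Delta^{0.48}$.

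Let $\beta^i$ be the concatenation of the segments of excursion $i$, started at the position of $X$. The excursion ends after the first block which is faulty or in which $\bar\beta^i$ leaves $O_i$, and in any case after $\fl{r^{0.041}}$ blocks. We then extend $\beta^i$ by independent increments. Thus $\beta^i$ is a Brownian motion given the past at the start of the excursion. Summing the errors of the blocks, we find that during excursion $i$
\begin{equation}\label{near}
\begin{gathered}
|X-\beta^i|\le r^{0.985}\text{ at corresponding times of non-faulty blocks, and}\\
\text{$\bar X$ is always within $r^{0.995}$ of the value of $\bar\beta^i$ at the start of the current block.}
\end{gathered}
\end{equation}
In particular all blocks take place in $\T(z,50R)$, so the construction gives $X$ its correct law.

For a tile $y$ that is unspoiled at the start of excursion $i$, let $V_i(y)$ be the number of visits of $\bar\beta^i$ to $B(y,1.1r)$, separated by exits from $B(y,1.9r)$, before it leaves $O_i$. For other tiles let $V_i(y)=0$. Let $h_i(y)$ be the conditional probability that $V_i(y)\ge1$. Since $d-1\ge3$, we have $E_ie^{cV_i(y)}\le1+Ch_i(y)$. By \eqref{near}, excursion $i$ adds at most $V_i(y)$ to $N(y,r)$ for each initially unspoiled $y$.

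The following are likely for the first $r^{0.01}$ excursions. Each $\bar\beta^i$ leaves $O_i$ before time $t_*$, so the limit on the number of blocks is not reached. All $V_i(y)$ are at most $C\log R$. The coupling \eqref{block} fails in at most $C$ blocks. Finally, each $\bar\beta^i$ satisfies
\begin{equation}\label{mod}
|\bar\beta^i_t-\bar\beta^i_s|\le(1+\sqrt{t-s})\log R\qquad\text{for }0\le s\le t\le2t_*.
\end{equation}

Consider a faulty block in which the coupling did not fail. By \eqref{block} and \eqref{mod}, $X$ is not $\Delta$-clear on it. By \eqref{near}, the block lies in $\T(y,9r)$ for a tile $y$ that was unspoiled when the excursion began, and $N(y,r)\le m(r)/2+C\log R\le m(r)$ throughout the block. By Lemma \ref{descent}, $y$ failed during this excursion. So by Step 1 these excursions contain at most $C$ faulty blocks.

An excursion without a faulty block ends at distance at least $7r$ from all unspoiled tiles. It is therefore followed by an idle phase, and the next excursion begins with a new visit to an unspoiled tile. Each tile can start at most $m(r)/2$ excursions in this way. Hence there are fewer than $r^{0.01}$ excursions altogether, and the statements above apply to all of them.

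\medskip
\textbf{Step 3: Strands.}
Let $N_0$ be a large constant, to be fixed in Step 4. Let $\sigma$ be the first time at which either $N_n(z,R)>m(R)$ or more than $N_0$ tiles in $B(z,30R)$ are saturated. Up to time $\sigma$, at most $N_1=N_0+C$ tiles in $B(z,30R)$ are spoiled. From now on we consider $X$ only up to time $\sigma$.

While $X$ is idle in $\T(z,39R)$, its projection is within $r$ of a spoiled tile. So an idle phase that meets $\T(z,28R)$ has projected diameter at most $3N_1r$, and the following excursion is started by a tile within $3r$ of a spoiled one. By the end of Step 2,
\begin{equation}\label{idle}
\text{at most $CN_1m(r)$ idle phases meet }\T(z,28R).
\end{equation}

A \emph{strand} begins with the first block that starts in $\T(z,15R)$ while no strand is running. It ends when a block starts outside $\T(z,20R)$. Let $B^j$ be the concatenation of the Brownian segments of strand $j$, started at the position of $X$ and extended afterwards by independent increments, and let $Z^j=\bar B^j$. Again $B^j$ is a Brownian motion given the past at the start of the strand. It is likely that the first $\log^3R$ of the $Z^j$ satisfy \eqref{mod} and leave $B(z,21R)$ before time $t_*/2$.

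No tile is spoiled at time $0$. It follows that every time at which $X\in\T(z,14R)$ belongs to a strand, and that all strands but the first start outside $\T(z,14R)$. For a time $n$ in strand $j$, let $t(n)$ be the time, on the clock of $B^j$, at which the latest block started. Adding the errors from all blocks and idle phases, and using \eqref{idle}, we get
\begin{equation}\label{strand}
|\bar X_n-Z^j_{t(n)}|\le CN_1^2\,r\,m(r)\le f.
\end{equation}
In particular each strand uses Brownian time at most $t_*$.

Each $Z^j$ hits $B(z,R/2)$ before leaving $B(z,19R)$ with conditional probability at least $c$. If the strand is completed, this produces a new visit to $\T(z,R)$, by \eqref{strand}. So by \eqref{lower} it is likely that
\begin{equation}\label{fewstrands}
\text{there are at most $Cm(R)$ strands.}
\end{equation}

\medskip
\textbf{Step 4: Few tiles are saturated.}
Suppose that $\sigma<\infty$ and that more than $N_0$ tiles in $B(z,30R)$ are saturated at time $\sigma$. We will reach a contradiction. Let $x_i$ be the starting point of $\bar\beta^i$, let $G_O$ be the Green function of Brownian motion in $O\subset\R^{d-1}$, and define
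\[
u(x)=\sum_iG_{O_i}(x_i,x),
\]
where the sum is over the excursions begun by time $\sigma$.

We first bound $u$ from above. Let $T_i$ be the time that $\bar\beta^i$ spends in $B(z,R/2)$ before leaving $O_i$. It is likely that all $T_i$ are at most $CR^2\log R$. We use this bound for the excursions with a faulty block and for the last excursion. By \eqref{near} and \eqref{strand}, the sum of the other $T_i$ is at most the total time that the $Z^j$ spend in $B(z,R)$. By \eqref{fewstrands} and \eqref{upper}, it is likely that this is at most $CR^2m(R)$. Kac's moment formula gives $E_iT_i^2\le CR^2E_iT_i$, so by \eqref{lower} it is likely that
\begin{equation}\label{uupper}
\int_{B(z,R/2)}u=\sum_iE_iT_i\le CR^2m(R).
\end{equation}

For the lower bound, let $y$ be a saturated tile. It is not visited in idle phases before it is spoiled, so $\sum_iV_i(y)\ge m(r)/2-1$. By \eqref{upper}, it is likely that $\sum_ih_i(y)\ge cm(r)$ for all such $y$. Whenever $h_i(y)>0$, the set $O_i$ contains the open ball of radius $8r$ about $y$. The strong Markov property then gives $G_{O_i}(x_i,\cdot)\ge ch_i(y)r^{3-d}$ on $B(y,r)$.

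Let $F_s$ and $F_f$ be the unions of the closed balls $B(y,r)$ over the tiles that are, respectively, saturated and failed at time $\sigma$. We have shown that $u\ge cm(r)r^{3-d}$ on $F_s$. The closure of $B(z,38R)\setminus(F_s\cup F_f)$ is contained in every $O_i$, so $u$ is superharmonic on a neighborhood of it. Thus for $x\in B(z,R/2)$,
\[
u(x)\ge cm(r)r^{3-d}\Big(P_x\big(\text{hit $F_s$ before leaving }B(z,38R)\big)-P_x(\text{hit }F_f)\Big),
\]
where $P_x$ is the law of Brownian motion in $\R^{d-1}$.

The set $F_s\cap B(z,31R)$ has volume at least $cN_0r^{d-1}$, and hence capacity at least $cN_0^{1/3}r^{d-3}$. So the first probability is at least $cN_0^{1/3}(r/R)^{d-3}$. By Step 1, the integral of the second over $B(z,R/2)$ is at most $Cr^{d-3}R^2$. Therefore
\[
\int_{B(z,R/2)}u\ge cR^2m(r)\big(cN_0^{1/3}-C\big).
\]
Since $m(R)\le2m(r)$, this contradicts \eqref{uupper} for a large enough $N_0$, which we now fix.

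Thus every $n$ with $N_n(z,R)\le m(R)$ satisfies $n<\sigma$. It remains to verify (R1)--(R3) before time $\sigma$.

\medskip
\textbf{Step 5: Properties (R3) and (R1).}
By \eqref{strand} and \eqref{mod}, a passage as in (R3) uses Brownian time at least $cR^2/\log^2R$. All but $C$ of its blocks last $\Delta$ steps, and (R3) follows.

Let $y\in B(z,10R)$ and $S\in[R^{1-\kappa/2},R^{1-\kappa/8}]$. Note that $\rho=S^{1-20\lambda}\ge R^{1-0.7\kappa}$, which is much larger than $f$. For $j\ge2$, the path $Z^j$ enters $B(y,4R^{1-\kappa/8})$ with conditional probability at most $CR^{-\kappa/8}$. By \eqref{fewstrands} and a union bound over lattice points, it is likely that for every $y$ at most $C$ of the $Z^j$ enter $B(y,3R^{1-\kappa/8})$. Call these strands \emph{relevant} to $y$. It is also likely that, for all $j$, $y$ and $S$, the path $Z^j$ makes at most $C\log R$ visits to $B(y,1.1S)$ separated by exits from $B(y,1.9S)$. Hence $N_n(y,S)\le C\log R\le m(S)$.

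We turn to thinness. The \emph{marks} are the spoiled tiles in $B(z,30R)$ and the projected starting points of the faulty blocks. As exceptional tubes we take the t. As exceptional tubes we take the tubes of radius $S^{1-18\lambda}$ about the marks; there are at most $N_1+C$ of them.

Let $\hat B^j$ be the path $B^j$ with its last coordinate reset to that of $X$ whenever, before time $\sigma$, a new excursion begins within the strand. A reset follows an idle phase or a faulty block, so it occurs only when $Z^j$ is within $2f$ of a mark. By \eqref{near} and \eqref{strand}, $|X-\hat B^j|\le3f$ at corresponding times of non-faulty blocks. Let $\mu$ be the sum of the occupation measures of $\hat B^j[0,2t_*]$ over the relevant strands.

To check \eqref{T1}, let $\psi(x)=(\rho^2+|x-y'|^2)^{-1/4}$ on $\R^{d-1}$. Since $d-1\ge3$, the Laplacian of $\psi$ is at most $-\psi^5/4$. So
\[
\psi(Z^j_t)\exp\Big(\frac18\int_0^t\frac{ds}{\rho^2+|Z^j_s-y'|^2}\Big)
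\]
is a supermartingale. For $y'\in B(z,R^2)$, \eqref{mod} gives $R^{-2}\le\psi(Z^j_t)\le1$ up to time $2t_*$. Hence it is likely that the integral up to time $2t_*$ is at most $C\log R$, for all $j$, all $S$ and all lattice points $y'\in B(z,R^2)$. The bound extends to real $y'$ at the cost of a constant factor, and it is trivial for $y'\notin B(z,R^2)$.

To check \eqref{T2}, let $a$ be a point of the path in $\T(y,S)$ outside the exceptional tubes. It belongs to a non-faulty block of a relevant strand $j$, and corresponds to an integer time $s\le t_*$ on the clock of $B^j$. By \eqref{mod} there is no reset during $[s,s+w^2]$.

Let $\chi_\ell$ be the exit time of $B^j_{s+t}-B^j_s-bte_d$ from the ball of radius $\ell/4$. For $t\le\min(\chi_\ell,\ell^2/4)$ we have $\hat B^j_{s+t}\in a+D_\ell$. Therefore
\[
\frac{\mu(a+D_\ell)}{\ell^2}\ge U_\ell:=\min\Big(\frac14,\frac{\chi_\ell-\chi_{\ell/2}}{\ell^2}\Big).
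\]
For fixed $s$ the variables $U_\ell$ are i.i.d.\ and positive, and there are at least $c\log R$ of them. Since $Ee^{-\theta U_\ell}\to0$ as $\theta\to\infty$, Chernoff's bound shows that for small enough $c$ it is likely that $\sum_\ell U_\ell\ge c\log R$ for all $j$, $s$ and $S$.

This proves (R1) with a constant $J$ that depends only on $d,L,q$. We now fix this $J$.

\medskip
\textbf{Step 6: Crossings contain doors.}
We show that every passage from $\T(z,10R)$ to the complement of $\T(z,11R)$ contains an $R^{1/2}$-door.

Divide the clock of each $Z^j$ into \emph{slots} of length $\ell^2$, where now $\ell=R^{1-\kappa/4}$. For a slot starting at time $s$, let $\Gamma$ be the union of $Z^j[0,s]$ and the sets $Z^i[0,t_*]$, $i<j$. By \eqref{mod} and \eqref{fewstrands}, the $20f$-neighborhood of $\Gamma$ has volume at most $R^2f^{d-3}\log^8R$, which is $o(\ell^{d-1})$.

Let $U$ be independent and uniform on $[\ell,2\ell]$, and let $\tau$ be the first time after $s$ at which the height of $Z^j$ exceeds its value at time $s$ by $U$. Call the slot \emph{successful} if
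\begin{itemize}
\item $\tau\le s+\ell^2/2$ and $\dist(Z^j_\tau,\Gamma)>20f$, and
\item during $[\tau,\tau+f^2]$ the path stays within $5f$ of $Z^j_\tau$, and ends at least $4f$ higher than $Z^j_\tau$.
\end{itemize}
The conditional density of $Z^j_\tau$ is at most $C\ell^{-(d-1)}$. So whenever the volume bound holds, the slot is successful with conditional probability at least $c$. It is therefore likely that any $\log^2R$ consecutive slots before time $t_*$ include a successful one. The passage uses Brownian time at least $cR^2/\log^2R$, so it covers a successful slot.

Let $n$ be the first time with $t(n)\ge s$ at which $X_n$ is at least $2f$ higher than $Z^j_\tau$. By \eqref{strand}, $t(n)\in(\tau,\tau+f^2]$, and so $|\bar X_n-Z^j_\tau|\le6f$. Earlier points from this slot are lower than $X_n$. All other earlier points in $\T(z,14R)$ project to within $f$ of $\Gamma$. So $n$ is an $f$-door, and $f\ge R^{1/2}$.

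\medskip
\textbf{Step 7: The walk does not linger in the tube.}
To prove (R2) we must exclude long idle phases, during which the walk could travel far along a spoiled tube.

Let $h=\ce{r\log R}$, which is accessible. An idle time $n$ with $X_n\in\T(z,13R)$ is a \emph{gate} if there is no $n'<n$ such that
\begin{equation}\label{climb}
|\bar X_{n'}-\bar X_n|\le4h\log^2h,\qquad|(X_{n'}-X_n)\cdot e_d|\le R^3,\qquad(X_{n'}-X_n)\cdot e_1>1.
\end{equation}
After a gate, a path in the event $H(h)$ is out of range of the past once it has made $\ell_0$ steps. So by Lemma \ref{half}, with conditional probability at least $ch^{-2}$ the height of $X$ increases by at least $h$ in the next $h^2$ steps. Since $h>3N_1r$, this ends the idle phase.

Select gates successively, each being the first gate at least $h^2$ steps after the previous selected one. By \eqref{lower} and \eqref{idle}, it is likely that at most $R^3$ gates are selected. Also, by \eqref{fewstrands}, there are at most $R^3$ non-idle times at which $X\in\T(z,14R)$.

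Start from any idle time $n$ with $X_n\in\T(z,12R)$. If it is not a gate, pass to a time $n'$ as in \eqref{climb}, and repeat until reaching a gate or a non-idle time. As long as the times are idle, the projected positions lie within $r$ of the at most $N_1$ spoiled tiles, and consecutive ones are within $4h\log^2h$ of each other. So they all lie within $R/2$ of the first one. Each move raises the height by more than $1$, and hence there are at most $R$ moves.

It follows that the last coordinates of all the points visited in $\T(z,12R)$ are covered by $2R^3$ intervals of length $3R^4$. Consequently, every piece of the path that stays in $\T(z,12R)$ has diameter less than $R^8$.

Now consider the successive entrances to $\T(z,11R)$ that are separated by exits from $\T(z,12R)$. Between any two of them a block starts, so there are at most $R$ of them. Apply Assumption \ref{a3} $\ce{\log^2R}$ times after each entrance. It is likely that after each one, in fewer than $R^{9q}$ steps, the walk either leaves $\T(z,12R)$ or traces a path of diameter more than $R^8$. We have just excluded the second possibility. So every interval as in (R2) contains an exit from $\T(z,12R)$, and hence a door by Step 6. This proves Proposition \ref{propG}.\qed

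\section{The functional limit law}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\bA(t)$ holds for all $t$. For $t\le t_1$ this follows from Assumption \ref{a2}, after decreasing $\e_0$ if necessary, because both $W$ and $Y$ then agree with simple random walk with probability at least $1-t_1^{-\nu}$.

Suppose that $\bA(t)$ holds for $t\le T$, where $T\ge t_1$. Order the statements $\bC(t)$ and $\bG(R)$ by the values of $t$ and $R^{1.96}$. By Propositions \ref{propC} and \ref{propG} and induction, $\bC(t)$ holds for $t\le T$, and $\bG(R)$ holds for all $R\ge R_0$ with $R^{1.96}\le T$.

Let $t=T+1$ and $s\in[t^{0.8},t^{0.9}]$. By Lemma \ref{clear} with $R=\ce{t^{0.505}}$, the walk $W$ is $s$-clear on $[0,t]$ with probability at least $1-t^{-5\nu}$. Apply $\bC(s)$ on consecutive intervals of length $s$. Each fresh walk so obtained is independent of the preceding ones. There are at most $t^{0.2}+1$ intervals. So the total error is at most $Ct^{0.23}$, outside an event of probability $Ct^{0.2-1.6\nu}+t^{-5\nu}\le t^{-\nu}$. This proves $\bA(T+1)$.

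We may now apply Lemma \ref{BM} with $T=\infty$. It gives the functional limit theorem at once. It also gives $P(|X_t-tv|>t^{0.6})\le2t^{-20}$ for large $t$, and so $X_n/n\to v$ almost surely.

For transience, use the coordinates of Section \ref{sec:prelim} for the limiting pair $(v,\Sigma)$. If $|X_n|\le t^{0.48}$ for some $n\in[t^{0.99},t]$, then either the coupling fails or $\bar\beta$ enters $B(0,2t^{0.48})$ after time $t^{0.99}$. This has probability at most $Ct^{-0.015}$. These bounds are summable along $t=\fl{2^{1.01^k}}$, and the corresponding intervals cover all large times. Hence $|X_n|\to\infty$ almost surely.

Finally, $v_k$ and $\Sigma_k$ are continuous functions of finitely many values of $p$, and by \eqref{cauchy} they converge uniformly over the rules considered. So $v$ and $\Sigma$ are continuous.
\end{proof}

\section{Markovian cookie stacks}\label{sec:cookie}

\begin{proof}[Proof of Corollary \ref{cookie}]
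Under the averaged law, the next step from $x$ is distributed as the conditional mean of the next cookie at $x$, given the earlier departures from $x$. So Assumption \ref{a1} holds with $L=0$, and Assumption \ref{a2} holds.

To check Assumption \ref{a3}, condition further on the current cookie labels at all sites. Let $g(i)$ be the mean step of $\omega^i$, and let $g_*$ be its stationary average. The equation $\varphi-\mathsf K\varphi=g-g_*$ has a solution with $|\varphi|\le C_{\mathsf K}\e$, which is at most $1/4$ for small $\e$. Let $Y_0=0$. When the walk takes a step $\xi$ and the label at the site it leaves changes from $i$ to $i'$, add $\xi+\varphi(i')-\varphi(i)$ to $Y$. The increments of $Y$ have conditional mean $g_*$ and length in $[1/2,3/2]$.

The $\varphi$-terms telescope at each site. So until the time $\tau$ at which the walk has moved farther than $r$, we have $|Y|\le\varrho:=C_dr^d$. If $|g_*|\ge1/(16\varrho)$, optional stopping for $Y_n-ng_*$ gives $E\tau\le C\varrho^2$. Otherwise $|Y_n|^2-n/8$ is a submartingale up to time $\tau$, and the same bound follows. Hence Assumption \ref{a3} holds with $q$ depending only on $d$.
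\end{proof}

The same argument applies to i.i.d.\ stacks with boundedly many weak cookies, if $\varphi$ is taken to be the total drift left in the stack. For weakly once-reinforced random walk one takes for $Y$ the martingale whose increments are the steps divided by the current conductances.

\begin{rem}
The velocity can vanish for a reason other than symmetry. Fix a small $a\in\R^d\setminus\{0\}$. For $|g|\le|a|$, consider the stack of period two that alternates between the cookies
\[
\omega^\pm(\xi)=\frac1{2d}+\frac{(g\pm a)\cdot\xi}2,
\]
whose mean steps are $g\pm a$. Its velocity satisfies $|v(g)-g|\le|a|$ and is continuous in $g$. By Brouwer's theorem the map $g\mapsto g-v(g)$ has a fixed point, and there $v=0$. This walk is transient and diffusive by Corollary \ref{cookie}, although it is not ballistic, not a martingale, and not invariant under $x\mapsto-x$.
\end{rem}

Three restrictions remain. The interaction must be weak. Assumption \ref{a3} excludes general random walks in random environment, where the exit time from a ball can be exponential in its radius. Finally, our method says nothing in dimensions two and three. For $d=3$ the range of simple random walk has variance of order $n\log n$. This suggests that the zero-speed walks of the last remark may have logarithmic corrections in that dimension, so that Theorem \ref{main} would fail there. We have no proof of this.

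\end{document}
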